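\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{pb}{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{expl}{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Circle}{\mathbb{S}^{1}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\riem}{\mathfrak{exp}}
\newcommand{\DiffS}{\mathrm{Diff}^{\infty}(\mathbb{S}^{1})}
\newcommand{\DiffSthree}{\mathrm{Diff}_{3}^{\infty}(\mathbb{S}^{1})}
\newcommand{\RotS}{\mathrm{Rot}(\mathbb{S}^{1})}
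\newcommand{\Dthree}{\mathcal{D}_{3}^{q}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\op}[1]{\mathbf{op}\left(#1\right)}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Long time behaviour of Sobolev geodesics]{Long time behaviour of geodesics of fractional Sobolev metrics on the diffeomorphism group of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{58D05, 35Q53, 35B40, 37K40}
\keywords{Euler equation, diffeomorphism group of the circle, singular solutions, growth of Sobolev norms, Weil--Petersson metric}

\begin{abstract}
We describe the long time behaviour of the geodesic flow of the homogeneous Sobolev metric $\dot{H}^{s}$ on the diffeomorphism group of the circle modulo rotations, for every $s>3/2$ and without any smallness or symmetry assumption. Every non-trivial smooth solution of the Euler equation stays bounded in $H^{q}$ for $q<2s-3/2$ and grows exponentially in $H^{2s}$. If the initial momentum has finitely many sign changes, as it does for analytic data and for generic smooth data, the solution converges strongly to a finite dimensional family of singular solutions, whose momentum is carried by finitely many point dipoles. The same results hold for the $H^{s}$ metric, $s\ge 2$, on an open cone of data which contains all data of mean zero. They rest on a monotonicity formula for the Hilbert transform of the momentum. At the critical exponent, this formula shows that the exponential map of the Weil--Petersson metric is a global diffeomorphism in the smooth category.
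\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\label{sec:introduction}

Since Arnold's work on ideal fluids~\cite{Arn1966}, many evolution equations have been recognized as geodesic equations of right-invariant metrics on diffeomorphism groups, and the method of Ebin and Marsden~\cite{EM1970} has become the usual way to solve them for short times. On the group $\DiffS$, the metric with inertia operator $A$ leads to the \emph{Euler equation}
\begin{equation}\label{eq:Euler}
  m_{t}+um_{x}+2u_{x}m=0,\qquad m=Au,
\end{equation}
for the velocity $u$ and the momentum $m$. Let $A$ be a Fourier multiplier of order $2s$, such as the inertia operator of the Sobolev metric $H^{s}$ or of its homogeneous version $\dot{H}^{s}$. Escher and Kolev proved that~\eqref{eq:Euler} is locally well-posed in the smooth category for $s\ge1/2$~\cite{EK2014}, and globally for $s>3/2$~\cite{EK2014a}. Global existence at the critical exponent was obtained in~\cite{PW2018,BKP2020}. For breakdown below it, see~\cite{BPV2025,Frac2026}.

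These results do not tell what a global solution looks like at large times. Equation~\eqref{eq:Euler} has \emph{singular solutions}, whose momentum is carried by finitely many points. Numerical experiments~\cite{FH2001} suggest that they emerge from smooth data whether or not the equation is integrable, and Holm and Marsden~\cite{HM2005} called for a theory of this phenomenon. For the Camassa--Holm equation on the line, inverse spectral theory provides one~\cite{ET2013}. Without integrability, we are not aware of any published description of the asymptotics for large data.

\begin{pb}
What are the limit points, as $t\to\infty$, of a global smooth solution of~\eqref{eq:Euler}? In particular, are they singular solutions?
\end{pb}

The difficulty is that the equation is Hamiltonian and reversible, and that on the circle no radiation can escape to infinity. We show that it has a Lyapunov functional nevertheless. Let $\varphi$ be the flow of $u$ and $H$ the Hilbert transform. It is classical that $\varphi_{x}^{2}\,(m\circ\varphi)$ does not depend on time. Our starting point (Theorem~\ref{thm:monotonicity}) is that, for the $\dot{H}^{s}$ metric with $s>3/2$ and for any non-trivial solution,
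\begin{equation*}
  \varphi_{x}^{2}\,(Hm\circ\varphi)\quad\text{is strictly decreasing in time, at every point of the circle.}
\end{equation*}
Since $m+iHm$ is the boundary value of a holomorphic function, this one-sided information can be exploited by the methods of Hardy spaces.

The first consequence concerns \emph{all} non-trivial smooth solutions (Theorem~\ref{thm:growth}). They are bounded in $H^{q}$ for $q<2s-3/2$. This exponent is larger than $s$, so that every orbit is relatively compact in the energy space. On the other hand, the $H^{2s}$ norm of every one of them grows exponentially, which is the fastest possible rate.

Our main result (Theorem~\ref{thm:resolution}) answers the problem when the initial momentum changes sign at most $2N$ times. This covers all real analytic data and an open dense set of smooth data. If $K$ is the Green function of $A$, we prove that
\begin{equation*}
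  u(t)=\sum_{j=1}^{N}\Big(p_{j}(t)K\big(\cdot-y_{j}(t)\big)+\mu_{j}(t)K'\big(\cdot-y_{j}(t)\big)\Big)+o(1)
\end{equation*}
in $H^{q}$, for every $q<2s-3/2$. Here $\mu_{j}\ge0$, and the $y_{j}$ are the particles at which the momentum passes from positive to negative values. No energy is left in the remainder. The limit motion is that of a Hamiltonian system with at most $N$ degrees of freedom, and the $H^{q}$ norm grows exponentially for every $q>2s-3/2$. For $N=1$, the solution converges to an explicit travelling wave (Corollary~\ref{cor:one-jet}). All these statements hold as well for the $H^{s}$ metric on $\DiffS$, $s\ge2$, on an open cone of initial data which contains the non-zero data of mean zero.

\begin{rem}
We do not identify the limit points when the momentum has infinitely many sign changes. For $N\ge2$, we do not prove that the limit motions are travelling waves. For the $H^{s}$ metric, some restriction on the data is necessary, because $\norm{m}_{L^{1}}$ is conserved when $m$ has a constant sign, and no dipole can then form.
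\end{rem}

The formula survives, in a weaker form, for the Weil--Petersson metric on $\DiffS/\PSL(2,\RR)$, which has the critical order $s=3/2$. There it says that the Schwarzian derivative is concave along geodesics. Sharon and Mumford~\cite{SM2006} proposed this metric to compare smooth plane shapes. Gay-Balmaz and Ratiu~\cite{GR2015} proved that two shapes are joined by a unique geodesic in the completion constructed by Takhtajan and Teo~\cite{TT2006}, whose elements need not be differentiable. We show that this geodesic is smooth, and more precisely that the exponential map is a global diffeomorphism of Fr\'{e}chet manifolds (Theorem~\ref{thm:WP}).

Several ideas used below have precedents. Bauer, Kolev and Preston~\cite{BKP2016} found that the commutator $uu_{xx}+H(uHu_{xx})$ is a sum of squares, and identities of this kind were used in~\cite{PW2018,BKP2020} to control $u_{x}$. Ours is of the same family, but involves the momentum itself. The concavity of the Schwarzian derivative is an infinitesimal relative of Wolpert's convexity of length functions~\cite{Wol1987}. Singular solutions with dipoles, and their formation by merging of point particles, appear in~\cite{MM2013,CHJM2014}. The closest result in spirit is due to Elgindi, Murray and Said~\cite{EMS2022}, who used a monotone quantity to prove that scale-invariant planar ideal flows relax to jump profiles.

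Section~\ref{sec:framework} fixes the class of metrics and recalls the conservation laws. The monotonicity formula is proved in Section~\ref{sec:monotonicity}. It is applied to general smooth solutions in Section~\ref{sec:growth}, and the main theorem is the object of Section~\ref{sec:resolution}. Section~\ref{sec:WP} deals with the Weil--Petersson metric. Appendix~\ref{sec:multipliers} contains the algebraic part of the argument, and Appendix~\ref{sec:conjugate} two estimates for conjugate functions.

\section{Geometric framework}
\label{sec:framework}

We let $\Circle=\RR/2\pi\ZZ$ and $\hat{u}(k)=\frac{1}{2\pi}\int u\,e^{-ikx}\,dx$. The Fourier multiplier with symbol $a$ is written $\op{a(k)}$. The Hilbert transform $H=\op{-i\sgn k}$ is the convolution with $\frac{1}{2\pi}\cot(x/2)$. Brackets $\langle\cdot,\cdot\rangle$ denote the pairing between distributions and functions. The letters $c$ and $C$ stand for positive constants, which may depend on the solution but not on time.

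Up to the end of Section~\ref{sec:resolution}, the inertia operator is $A=\op{a(k)}$, where $a$ is even and positive, and extends to a smooth function on $\RR$ with
\begin{equation*}
  a^{(j)}(\xi)=\mathcal{O}(\abs{\xi}^{2s-j})\quad(j\ge0),\qquad a(k)\ge c\abs{k}^{2s},\qquad s>3/2.
\end{equation*}
For each smooth $u_{0}$, equation~\eqref{eq:Euler} has a unique global smooth solution~\cite{EK2014,EK2014a}. The corresponding geodesic is the flow $\varphi$, defined by $\varphi_{t}=u\circ\varphi$ and $\varphi(0)=\id$. With $m_{0}=Au_{0}$, equation~\eqref{eq:Euler} is equivalent to
\begin{equation}\label{eq:momentum}
  \varphi_{x}^{2}\,(m\circ\varphi)=m_{0}.
\end{equation}
The energy $\norm{u}_{A}^{2}=\langle m,u\rangle$ and the mean momentum $\bar{m}=\hat{m}(0)$ are conserved. Hence so is
\begin{equation*}
  \mathcal{E}:=\sum_{k\ge1}a(k)\abs{\hat{u}(k)}^{2}.
\end{equation*}

\begin{expl}
The $H^{s}$ metric corresponds to $a(k)=(1+k^{2})^{s}$.
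\end{expl}

\begin{expl}
The $\dot{H}^{s}$ metric on $\DiffS/\RotS$ corresponds to the degenerate operator $\op{\abs{k}^{2s}}$. After a time dependent rotation, a solution of its Euler equation has mean zero. It is then a solution with $\bar{m}=0$ of~\eqref{eq:Euler} for $a(k)=\abs{k}^{2s}+\delta_{0}(k)$, and conversely. We always regard $\dot{H}^{s}$ geodesics in this way.
\end{expl}

\begin{lem}\label{lem:upper}
We have $\norm{u_{x}(t)}_{L^{\infty}}\le C$ and, for each $q$, $\norm{u(t)}_{H^{q}}\le C_{q}e^{C_{q}t}$ for $t\ge0$.
\end{lem}

\begin{proof}
The first bound follows from the conservation of energy. Differentiating~\eqref{eq:Euler} $j$ times and using $\norm{u}_{C^{j+1}}\le C\norm{m}_{H^{j-1}}$, we get
\begin{equation*}
  \frac{d}{dt}\norm{m}_{H^{j}}\le C\norm{u_{x}}_{L^{\infty}}\norm{m}_{H^{j}}+C\norm{m}_{H^{j-1}}^{2},
\end{equation*}
where the last term is absent for $j=0$. We conclude by induction on $j$.
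\end{proof}

The Green function $K(x)=\frac{1}{2\pi}\sum_{k}a(k)^{-1}e^{ikx}$ is even, of class $C^{2}$, and smooth away from $0$. Its derivative $K'$ belongs to $H^{q}$ if and only if $q<2s-3/2$.

\begin{defn}
A \emph{jet field} located at $y_{1},\dotsc,y_{N}$, with \emph{masses} $p_{j}$ and \emph{strengths} $\mu_{j}$, is a vector field of the form
\begin{equation}\label{eq:jet}
  u=\sum_{j=1}^{N}\big(p_{j}K(\cdot-y_{j})+\mu_{j}K'(\cdot-y_{j})\big).
\end{equation}
Equivalently, $m=\sum_{j}(p_{j}\delta_{y_{j}}+\mu_{j}\delta'_{y_{j}})$.
\end{defn}

The kinetic energy $\frac12\norm{u}_{A}^{2}$ of a jet field is
\begin{equation*}
  \mathcal{H}(y,p,\mu)=\frac12\sum_{i,j}\Big(p_{i}p_{j}K+2p_{i}\mu_{j}K'-\mu_{i}\mu_{j}K''\Big)(y_{i}-y_{j}).
\end{equation*}
It is smooth where the $y_{j}$ are distinct, and $\partial\mathcal{H}/\partial p_{j}=u(y_{j})$.

\section{A monotonicity formula}
\label{sec:monotonicity}

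To an even symbol $a$ we attach the Hermitian form
\begin{equation*}
  \mathcal{M}_{a}(z):=\sum_{k,l\ge1}\big(2\max(k,l)-\min(k,l)\big)\,a\big(\min(k,l)\big)\,z_{k}\bar{z}_{l}
\end{equation*}
on rapidly decreasing sequences. For a real smooth function $u$, we set
\begin{equation*}
  F(u)(x):=2\,\mathcal{M}_{a}\Big(\big(\hat{u}(k)e^{ikx}\big)_{k\ge1}\Big).
\end{equation*}

\begin{lem}\label{lem:identity}
Let $a$ be any real, even symbol of polynomial growth. Along a smooth solution of~\eqref{eq:Euler}, the function
\begin{equation*}
  R:=\varphi_{x}^{2}\,(Hm\circ\varphi)
\end{equation*}
satisfies
\begin{equation}\label{eq:identity}
  \partial_{t}R=-\varphi_{x}^{2}\,\big(F(u)+2\bar{m}Hu_{x}\big)\circ\varphi.
\end{equation}
\end{lem}

\begin{proof}
By~\eqref{eq:Euler}, we have $\partial_{t}R=-\varphi_{x}^{2}\,(G\circ\varphi)$, where
\begin{equation*}
  G=H(um_{x}+2u_{x}m)-u(Hm)_{x}-2u_{x}Hm.
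\end{equation*}
With $z_{k}=\hat{u}(k)e^{ikx}$, so that $z_{-k}=\bar{z}_{k}$, this reads
\begin{equation*}
  G=\sum_{j,k\in\ZZ}(k+2j)\big(\sgn(j+k)-\sgn k\big)\,a(k)\,z_{j}z_{k}.
\end{equation*}
The terms with $k=0$ add up to $2\bar{m}Hu_{x}$. If $k\ge1$, only the indices $j=-l$ with $l\ge k$ contribute. The coefficient of $a(k)z_{k}\bar{z}_{l}$ is $2(2l-k)$ for $l>k$, and $k$ for $l=k$. The terms with $k\le-1$ are the complex conjugates of these. Their total is $2\mathcal{M}_{a}(z)$.
\end{proof}

\begin{defn}
The inertia operator $A$ is \emph{admissible} if there is $c_{A}>0$ such that
\begin{equation}\label{eq:admissible}
  \mathcal{M}_{a}(z)\ge c_{A}\sum_{k\ge1}a(k)\abs{z_{k}}^{2}
\end{equation}
for all $z$. In that case, we put $\sigma_{A}^{2}:=\sum_{k\ge1}k^{2}/a(k)$, which is finite, and we let $\mathcal{C}_{A}$ be the open cone of smooth initial data such that
\begin{equation*}
  \abs{\bar{m}}<\frac{c_{A}}{2\sigma_{A}}\,\mathcal{E}^{1/2}.
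\end{equation*}
\end{defn}

The next statement is proved in Appendix~\ref{sec:multipliers}.

\begin{prop}\label{prop:admissible}
The operator $\op{\abs{k}^{2s}+\delta_{0}(k)}$ is admissible for $s>3/2$, and $\op{(1+k^{2})^{s}}$ is admissible for $s\ge2$.
\end{prop}

Every non-zero $u_{0}$ of mean zero belongs to $\mathcal{C}_{A}$. The results which follow thus apply to \emph{all} non-constant geodesics of the $\dot{H}^{s}$ metric, for all $s>3/2$.

\begin{thm}[Monotonicity]\label{thm:monotonicity}
Let $A$ be admissible and $u_{0}\in\mathcal{C}_{A}$. There is $\kappa>0$ such that
\begin{equation}\label{eq:monotonicity}
  \partial_{t}R(t,x)\le-\kappa\,\varphi_{x}(t,x)^{2}\qquad\text{for all } t \text{ and } x.
\end{equation}
\end{thm}

\begin{proof}
We have $F(u)\ge2c_{A}\mathcal{E}$ by~\eqref{eq:admissible}, and $\abs{Hu_{x}}\le2\sum_{k\ge1}k\abs{\hat{u}(k)}\le2\sigma_{A}\mathcal{E}^{1/2}$. So~\eqref{eq:identity} gives the result with $\kappa=2c_{A}\mathcal{E}-4\sigma_{A}\abs{\bar{m}}\mathcal{E}^{1/2}$, which is positive and independent of time.
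\end{proof}

To turn~\eqref{eq:monotonicity} into a Lyapunov functional, we introduce
\begin{equation*}
  g:=m+iHm=\bar{m}+2\sum_{k\ge1}\hat{m}(k)e^{ikx},
\end{equation*}
and we keep the letter $g$ for its holomorphic extension to the unit disc. By~\eqref{eq:momentum},
\begin{equation}\label{eq:g-Lagrangian}
  \varphi_{x}^{2}\,(g\circ\varphi)=m_{0}+iR .
\end{equation}
For $\zeta\in\CC$, let
\begin{equation*}
  \Phi(\zeta):=\re\sqrt{-i\zeta}=\left(\frac{\abs{\zeta}+\im\zeta}{2}\right)^{1/2},
\end{equation*}
where the square root has non-negative real part. This function is continuous, non-negative and homogeneous of degree $1/2$. It vanishes exactly on the ray $-i[0,\infty)$ and is harmonic elsewhere, so it is subharmonic on $\CC$. For fixed $\re\zeta$, it is non-decreasing in $\im\zeta$ and tends to $0$ as $\im\zeta\to-\infty$. Finally,
\begin{equation}\label{eq:Phi}
  \Phi(\zeta)\le\abs{\zeta}^{1/2},\qquad\abs{\re\zeta}\le2\,\Phi(\zeta)\abs{\zeta}^{1/2}.
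\end{equation}

\begin{cor}\label{cor:Lyapunov}
Under the hypotheses of Theorem~\ref{thm:monotonicity}, the functional
\begin{equation*}
  V(t):=\int_{\Circle}\Phi(g(t,x))\,dx
\end{equation*}
is non-increasing, and $\Phi(g(t))\to0$ in measure as $t\to\infty$.
\end{cor}

\begin{proof}
Set $v:=\Phi(m_{0}+iR)$, which is non-increasing in $t$. By~\eqref{eq:g-Lagrangian}, we have $v=\varphi_{x}\,\Phi(g\circ\varphi)$, whence $V=\int v\,dx$ is non-increasing. Moreover, for $\eps>0$,
\begin{equation*}
  \abs{\set{\Phi(g(t))>\eps}}=\int_{\set{v>\eps\varphi_{x}}}\varphi_{x}\,dx\le\int_{\Circle}\min(\varphi_{x},v/\eps)\,dx .
\end{equation*}
Fix $x$. If $R(t,x)\to-\infty$, then $v(t,x)\to0$. Otherwise $\int_{0}^{\infty}\varphi_{x}(t,x)^{2}\,dt$ is finite by~\eqref{eq:monotonicity}. Since $\partial_{t}\log\varphi_{x}=u_{x}\circ\varphi$ is bounded, this forces $\varphi_{x}(t,x)\to0$. The last integrand therefore tends to $0$ pointwise, and it is dominated by $v(0,\cdot)/\eps$.
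\end{proof}

\section{Growth of Sobolev norms}
\label{sec:growth}

In this section, no assumption is made on the zeros of $m_{0}$.

\begin{thm}\label{thm:growth}
Let $A$ be admissible and $u_{0}\in\mathcal{C}_{A}$. Then:
\begin{enumerate}
  \item For $q<2s-3/2$, the orbit $\set{u(t);\;t\ge0}$ is bounded, and hence relatively compact, in $H^{q}$. This applies in particular to $q=s$.
  \item $m(t)\to0$ in measure as $t\to\infty$.
  \item For $q\ge2s$, we have $c\,e^{ct}\le\norm{u(t)}_{H^{q}}\le Ce^{Ct}$ for all $t\ge0$.
\end{enumerate}
\end{thm}

The proof compares two estimates of $g$ on either side of the exponent $1/2$. Since $V(t)\le V(0)$ and $g$ takes the value $\bar{m}$ at the centre of the disc, Lemma~\ref{lem:Kolmogorov} yields
\begin{equation}\label{eq:Hardy-bound}
  \int_{\Circle}\abs{g(t)}^{\gamma}\,dx\le\frac{C}{1-2\gamma},\qquad 0<\gamma<\frac12,\quad t\ge0,
\end{equation}
with $C$ independent of $\gamma$. Above $1/2$, the integrals diverge.

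\begin{lem}\label{lem:divergence}
For each $\gamma>1/2$, there is $c>0$ such that $\int\abs{g(t)}^{\gamma}dx\ge e^{ct}$ for all large $t$.
\end{lem}

\begin{proof}
Let $P(t)$ be the set where $Hm(t)\ge0$. By the Cauchy--Schwarz inequality,
\begin{equation*}
  \abs{P(t)}^{2}=\Big(\int_{\set{R\ge0}}\varphi_{x}\,dx\Big)^{2}\le2\pi\int_{\set{R\ge0}}\varphi_{x}^{2}\,dx .
\end{equation*}
For fixed $x$, inequality~\eqref{eq:monotonicity} shows that the integral of $\kappa\varphi_{x}^{2}$ over the times $t\ge0$ at which $R\ge0$ is at most $\abs{R(0,x)}$. Thus $\int_{0}^{\infty}\abs{P(t)}^{2}dt<\infty$, and $\abs{P(t)}\le\pi/2$ for $t$ outside a set of finite measure. By~\eqref{eq:Hardy-bound}, there is $\Lambda$ such that $\abs{\set{\abs{g(t)}>\Lambda}}\le\pi/2$ for all $t\ge0$. So, for $t$ outside a set of finite measure, we have $-\Lambda\le Hm<0$ on a subset of $\Circle$ of measure at least $\pi$.

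Write $R_{-}=\max(-R,0)$. Where $R<0$, we have
\begin{equation*}
  \partial_{t}\sqrt{R_{-}}\ge\frac{\kappa\varphi_{x}^{2}}{2\sqrt{R_{-}}}=\frac{\kappa\varphi_{x}}{2\sqrt{-Hm\circ\varphi}} .
\end{equation*}
Integrating and using~\eqref{eq:g-Lagrangian}, we obtain $c_{1}>0$ such that
\begin{equation}\label{eq:linear-growth}
  \int_{\Circle}\abs{g(t)}^{1/2}dx\ge\int_{\Circle}\sqrt{R_{-}(t)}\,dx\ge\frac{\kappa}{2}\int_{0}^{t}\int_{\set{Hm<0}}\frac{dx\,d\tau}{\sqrt{-Hm}}\ge c_{1}t-C .
\end{equation}

Now let $\eta>0$ and $t\ge4/\eta$. Put $\lambda=e^{\eta t}$ and $\gamma_{0}=\frac12-\frac{1}{\eta t}$. Separating the sets $\abs{g}\le\lambda$ and $\abs{g}>\lambda$, and applying~\eqref{eq:Hardy-bound} with the exponent $\gamma_{0}$, we get
\begin{align*}
  \int\abs{g}^{1/2}dx&\le\lambda^{1/2-\gamma_{0}}\int\abs{g}^{\gamma_{0}}dx+\lambda^{1/2-\gamma}\int\abs{g}^{\gamma}dx\\
  &\le C_{1}\eta t+e^{-(\gamma-1/2)\eta t}\int\abs{g}^{\gamma}dx,
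\end{align*}
where $C_{1}$ does not depend on $\eta$. We choose $\eta=c_{1}/(2C_{1})$ and compare with~\eqref{eq:linear-growth}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
By a theorem of Hardy and Littlewood~\cite[Theorem 6.4]{Dur1970}, the $k$-th Taylor coefficient of a function of the Hardy space of exponent $\gamma<1$ is at most $C_{\gamma}k^{1/\gamma-1}$ times its norm. So~\eqref{eq:Hardy-bound} gives, for each $\eps>0$,
\begin{equation}\label{eq:coefficients}
  \abs{\hat{m}(t,k)}\le C_{\eps}(1+\abs{k})^{1+\eps},\qquad t\ge0,
\end{equation}
which proves~(1). Assertion~(2) follows from the inequality $\abs{m}\le2\Phi(g)\abs{g}^{1/2}$, from Corollary~\ref{cor:Lyapunov} and from~\eqref{eq:Hardy-bound}. The lower bound in~(3) is Lemma~\ref{lem:divergence} with $\gamma=2$, because $\norm{g}_{L^{2}}\le C\norm{u}_{H^{2s}}$. The upper bound is Lemma~\ref{lem:upper}.
\end{proof}

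\section{Convergence to singular solutions}
\label{sec:resolution}

We say that $m_{0}$ has \emph{at most $2N$ sign changes} if there are distinct, cyclically ordered points $x_{1},x'_{1},\dotsc,x_{N},x'_{N}$ such that $m_{0}\le0$ on each arc $[x_{j},x'_{j}]$ and $m_{0}\ge0$ on the remaining arcs. By~\eqref{eq:momentum}, the momentum $m(t)$ has then the same property, relative to the points $\varphi(t,x_{j})$ and $\varphi(t,x'_{j})$. Such an $N$ exists when $u_{0}$ is real analytic. It also exists when the zeros of $m_{0}$ are simple, which is an open and dense condition.

\begin{thm}[Main Theorem]\label{thm:resolution}
Let $A$ be admissible and $u_{0}\in\mathcal{C}_{A}$. Suppose that $m_{0}$ has at most $2N$ sign changes.
\begin{enumerate}
  \item For every $q<2s-3/2$, the distance in $H^{q}$ from $u(t)$ to the set of jet fields located at $\varphi(t,x_{1}),\dotsc,\varphi(t,x_{N})$, with non-negative strengths, tends to $0$ as $t\to\infty$.
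  \item Every sequence $t_{n}\to\infty$ has a subsequence along which $u(t_{n}+t)$ converges in these spaces, locally uniformly in $t\in\RR$. The limit has the same energy as $u_{0}$. It is a jet field located at $N'$ distinct points $y_{j}(t)$, where $1\le N'\le N$, with constant strengths $\mu_{j}>0$, and
  \begin{equation}\label{eq:Hamilton}
    \dot{y}_{j}=\frac{\partial\mathcal{H}}{\partial p_{j}},\qquad\dot{p}_{j}=-\frac{\partial\mathcal{H}}{\partial y_{j}} .
  \end{equation}
  \item $\norm{u(t)}_{H^{q}}$ tends to infinity for $q=2s-3/2$. For $q>2s-3/2$, we have $c\,e^{ct}\le\norm{u(t)}_{H^{q}}\le Ce^{Ct}$ for all $t\ge0$.
\end{enumerate}
\end{thm}

The idea is the following. Corollary~\ref{cor:Lyapunov} says that the boundary values of $g$ approach the ray $-i[0,\infty)$ in measure. This alone would not pass to a weak limit. But on an arc where $m$ has a constant sign, $g$ is better than~\eqref{eq:Hardy-bound} predicts, and the convergence holds in the mean. The limit momentum must vanish there. At the remaining points, \eqref{eq:coefficients} leaves room only for masses and dipoles.

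\begin{prop}\label{prop:limit}
Under the hypotheses of Theorem~\ref{thm:resolution}, suppose that $t_{n}\to\infty$, that $u(t_{n})\to u_{*}$ in $H^{s}$, and that $\varphi(t_{n},x_{j})\to y_{j}$ for each $j$. Then $m_{*}=Au_{*}$ has the form
\begin{equation*}
  m_{*}=\sum_{y}\big(p_{y}\delta_{y}+\mu_{y}\delta'_{y}\big),\qquad\mu_{y}>0,
\end{equation*}
where $y$ runs over a non-empty subset of $\set{y_{1},\dotsc,y_{N}}$.
\end{prop}

\begin{proof}
Write $m_{n}=m(t_{n})$ and $g_{n}=g(t_{n})$. Since $V(t_{n})\le V(0)$, we may assume that the measures $\Phi(g_{n})\,dx$ converge weakly to a measure $\nu$. We may also assume that $\varphi(t_{n},x'_{j})\to y'_{j}$ for each $j$. Let $\Sigma$ be the finite set of all the $y_{j}$ and $y'_{j}$. The functions $g_{n}$ converge, locally uniformly in the disc, to
\begin{equation*}
  g_{*}(z)=\bar{m}+2\sum_{k\ge1}\hat{m}_{*}(k)z^{k}.
\end{equation*}
In steps (a) and (b), $I$ is a short closed arc such that the concentric arc $3I$ of triple length does not meet $\Sigma$. For large $n$, the function $m_{n}$ has a constant sign on $3I$.

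(a) \emph{The measure $\nu$ is supported in $\Sigma$.} The sequence $m_{n}$ is bounded in $H^{-s}$. By Lemma~\ref{lem:sign}, the integrals $\int_{I}\abs{g_{n}}^{3/4}dx$ are bounded, so that $\Phi(g_{n})$ is bounded in $L^{3/2}(I)$. It tends to $0$ in measure by Corollary~\ref{cor:Lyapunov}, and therefore in $L^{1}(I)$.

(b) \emph{Outside $\Sigma$, we have $m_{*}=0$ and $Hm_{*}\le0$.} The function $\Phi(g_{n})$ is subharmonic in the disc, so it is bounded by the Poisson integral of its boundary values. Hence $\Phi(g_{*})$ is bounded by the Poisson integral of $\nu$, and (a) gives
\begin{equation}\label{eq:Poisson}
  \Phi\big(g_{*}(\varrho e^{ix})\big)\le C(1-\varrho),\qquad x\in I,\quad 0\le\varrho<1 .
\end{equation}
In the interior of $3I$, the distribution $m_{*}$ has a sign, so it is a measure. Thus $\abs{g_{*}(\varrho e^{ix})}\le C(1-\varrho)^{-1}$ for $x\in I$, and~\eqref{eq:Phi} yields
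\begin{equation*}
  \abs{\re g_{*}(\varrho e^{ix})}\le C(1-\varrho)^{1/2},\qquad x\in I .
\end{equation*}
Now $\re g_{*}(\varrho e^{ix})$ tends to $m_{*}$, in the sense of distributions, as $\varrho\to1$. So $m_{*}$ vanishes outside $\Sigma$. It follows that $g_{*}$ is continuous up to $\Circle\setminus\Sigma$, with boundary value $iHm_{*}$. By~\eqref{eq:Poisson}, $\Phi(iHm_{*})=0$ there, which means $Hm_{*}\le0$.

(c) \emph{The singularities.} By (b), $m_{*}$ is a finite combination of Dirac masses on $\Sigma$ and of their derivatives. By~\eqref{eq:coefficients}, it belongs to $H^{-2}$, so that no derivative of order two or more occurs. Hence $m_{*}=\sum_{y\in\Sigma}(p_{y}\delta_{y}+\mu_{y}\delta'_{y})$, and near $y\in\Sigma$,
\begin{equation*}
  \pi\,Hm_{*}(x)=-\frac{\mu_{y}}{(x-y)^{2}}+\frac{p_{y}}{x-y}+\mathcal{O}(1).
\end{equation*}
This is non-positive on both sides of $y$. Therefore either $\mu_{y}>0$, or $\mu_{y}=p_{y}=0$. The second case cannot occur for all $y$, since $\norm{u_{*}}_{A}=\norm{u_{0}}_{A}>0$.

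(d) \emph{Their location.} Suppose that $y\in\Sigma$ is none of the $y_{j}$. Take an open arc $U$ around $y$ whose closure contains no other point of $\Sigma$. For large $n$, it contains no point $\varphi(t_{n},x_{j})$, and so exactly one point $\xi_{n}$ of the form $\varphi(t_{n},x'_{j})$. Then $(x-\xi_{n})m_{n}\ge0$ on $U$ and $\xi_{n}\to y$. In the limit, $(x-y)m_{*}=-\mu_{y}\delta_{y}$ is non-negative on $U$. By (c), we get $\mu_{y}=p_{y}=0$.
\end{proof}

To identify the limit motion, we need the weak form of the equation. For a smooth vector field $X$, set
\begin{equation*}
  B_{X}(m):=\langle m,uX_{x}-u_{x}X\rangle,\qquad u=A^{-1}m .
\end{equation*}
Smooth solutions of~\eqref{eq:Euler} satisfy, for time dependent $X$,
\begin{equation}\label{eq:weak}
  \frac{d}{dt}\langle m,X\rangle=\langle m,X_{t}\rangle+B_{X}(m).
\end{equation}

\begin{lem}\label{lem:weak}
The quadratic form $B_{X}$ extends continuously to $H^{-s}$, with a norm controlled by finitely many derivatives of $X$. Let $m$ be the momentum of a jet field~\eqref{eq:jet} located at distinct points, and let $X$ vanish near $y_{i}$ for $i\ne j$. Then
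\begin{equation*}
  B_{X}(m)=
  \begin{cases}
    -\partial\mathcal{H}/\partial y_{j} & \text{if } X=1 \text{ near } y_{j},\\
    p_{j}\,\partial\mathcal{H}/\partial p_{j} & \text{if } X=x-y_{j} \text{ near } y_{j}.
  \end{cases}
\end{equation*}
\end{lem}

\begin{proof}
The term $\langle m,uX_{x}\rangle$ is clearly continuous. After symmetrization,
\begin{equation*}
  \langle m,u_{x}X\rangle=i\pi\sum_{k,l}\big(l\,a(k)-k\,a(l)\big)\hat{X}(k-l)\,\hat{u}(l)\,\overline{\hat{u}(k)},
\end{equation*}
and the estimates on the symbol give
\begin{equation*}
  \abs{l\,a(k)-k\,a(l)}\le C(1+\abs{k-l})^{s+1}(1+\abs{k})^{s}(1+\abs{l})^{s}.
\end{equation*}
This proves the first assertion.

Let $f_{\eps}$ be the flow of $X$, and define $m_{\eps}$ by $\langle m_{\eps},Y\rangle=\langle m,(Y\circ f_{\eps})/f'_{\eps}\rangle$. We have $\partial_{\eps}\langle m_{\eps},Y\rangle=\langle m_{\eps},XY_{x}-X_{x}Y\rangle$. For smooth $m$, this gives
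\begin{equation*}
  \tfrac12\langle m_{\eps},A^{-1}m_{\eps}\rangle-\tfrac12\langle m,A^{-1}m\rangle=-\int_{0}^{\eps}B_{X}(m_{\tau})\,d\tau ,
\end{equation*}
and the identity extends to $m\in H^{-s}$ by density. For small $\eps$, the passage from $m$ to $m_{\eps}$ replaces $y_{j}$ by $y_{j}+\eps$ in the first case of the lemma, and $p_{j}$ by $e^{-\eps}p_{j}$ in the second. The other parameters are unchanged. It remains to differentiate at $\eps=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:resolution}]
(1) By Theorem~\ref{thm:growth}, every sequence $t_{n}\to\infty$ has a subsequence to which Proposition~\ref{prop:limit} applies, with $u(t_{n})\to u_{*}$ in $H^{q}$ for all $q<2s-3/2$. Translations act continuously on $K$ and $K'$ in these spaces. So $u_{*}$ is also the limit of jet fields located at the points $\varphi(t_{n},x_{j})$, with non-negative strengths. The distance thus tends to $0$ along a subsequence of any sequence, which proves~(1).

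(2) By~\eqref{eq:weak} and Lemma~\ref{lem:weak}, each function $\langle m(t),X\rangle$ is Lipschitz in $t$. As the orbit is relatively compact, $u$ is uniformly continuous with values in $H^{q}$, $q<2s-3/2$. By the Arzel\`{a}--Ascoli theorem, we may assume that $u(t_{n}+t)\to u_{*}(t)$ and $\varphi(t_{n}+t,x_{j})\to y_{j}(t)$, locally uniformly in $t$. The limit has the same energy as $u_{0}$ and satisfies the integrated form of~\eqref{eq:weak}. Moreover $\dot{y}_{j}=u_{*}(t,y_{j})$. Since $u_{*}$ is uniformly Lipschitz in $x$, two of the curves $y_{j}$ either coincide or never meet, and we discard repetitions.

By Proposition~\ref{prop:limit}, $u_{*}(t)$ is a jet field located at the $y_{j}(t)$, for every $t$. The equation for $y_{j}$ is the first one in~\eqref{eq:Hamilton}. Let $\chi$ be a cut-off function, equal to $1$ near $0$ and with small support. For $X=\chi(x-y_{j}(t))$, we have $\langle m_{*},X\rangle=p_{j}$ and $\langle m_{*},X_{t}\rangle=0$, so that~\eqref{eq:weak} and Lemma~\ref{lem:weak} give the second equation in~\eqref{eq:Hamilton}. For $X=(x-y_{j}(t))\chi(x-y_{j}(t))$, they give
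\begin{equation*}
  -\dot{\mu}_{j}=-p_{j}\dot{y}_{j}+p_{j}\frac{\partial\mathcal{H}}{\partial p_{j}}=0 .
\end{equation*}
If $\mu_{j}=0$, then $p_{j}$ vanishes identically by Proposition~\ref{prop:limit}, and we discard this index. At least one index remains.

(3) No limit point belongs to $H^{2s-3/2}$, so that $u(t_{n})$ cannot be bounded in this space for any sequence $t_{n}\to\infty$. Let $2s-3/2<q<2s$ and $\sigma=2s-q$. Since $\sigma<3/2$, there is $\gamma\in(1/2,1)$ with $\gamma(\sigma+1/2)<1$. By Lemma~\ref{lem:sign},
\begin{equation*}
  \int_{\Circle}\abs{g(t)}^{\gamma}dx\le C\norm{m(t)}_{H^{-\sigma}}^{\gamma}\le C\norm{u(t)}_{H^{q}}^{\gamma},
\end{equation*}
and the lower bound follows from Lemma~\ref{lem:divergence}. It then holds for all larger $q$. The upper bound is Lemma~\ref{lem:upper}.
\end{proof}

When $N=1$, the conservation laws determine the limit.

\begin{cor}\label{cor:one-jet}
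Let $A$ be admissible and $u_{0}\in\mathcal{C}_{A}$. Suppose that $m_{0}$ has two sign changes, and set
\begin{equation*}
  p=\int_{\Circle}m_{0}\,dx,\qquad\mu=\left(\frac{\norm{u_{0}}_{A}^{2}-p^{2}K(0)}{-K''(0)}\right)^{1/2}.
\end{equation*}
Then, as $t\to\infty$,
\begin{equation*}
  u\big(t,\cdot+\varphi(t,x_{1})\big)\to pK+\mu K'\quad\text{in } H^{q},\quad q<2s-3/2,
\end{equation*}
and $\varphi_{t}(t,x_{1})\to pK(0)$. The limit is the profile of a travelling wave of speed $pK(0)$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:limit}, any limit point of the translated solution has the form $p_{*}K+\mu_{*}K'$ with $\mu_{*}>0$. Its total momentum is $p_{*}$ and its energy is $p_{*}^{2}K(0)-\mu_{*}^{2}K''(0)$. Hence $p_{*}=p$ and $\mu_{*}=\mu$. The last two assertions follow by evaluating the limit at $0$, and from~\eqref{eq:Hamilton} with $N'=1$.
\end{proof}

\begin{expl}
For the $\dot{H}^{2}$ metric, equation~\eqref{eq:Euler} is the local equation
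\begin{equation*}
  u_{txxxx}+uu_{xxxxx}+2u_{x}u_{xxxx}=0 .
\end{equation*}
Every solution of mean zero such that $u_{xxxx}$ has two sign changes converges, up to rotations, to a positive multiple of the $2\pi$-periodic function equal to $-x(x-\pi)(x-2\pi)$ on $[0,2\pi]$.
\end{expl}

\begin{rem}
The bound $N'\le N$ is sharp. If $u_{0}$ has period $2\pi/N$ and $m_{0}$ has two sign changes per period, every limit point has the same period, so that $N'=N$. The behaviour as $t\to-\infty$ is obtained from the symmetry $u(t)\mapsto-u(-t)$. The dipoles then have negative strengths, and they sit at the particles $x'_{j}$.
\end{rem}

\section{The exponential map of the Weil--Petersson metric}
\label{sec:WP}

In this section $A=\op{\abs{k}(k^{2}-1)}$. As in~\cite[Section 6.2]{EK2014}, we identify $\DiffS/\PSL(2,\RR)$ with the group $\DiffSthree$ of diffeomorphisms which fix three given points. We write $\Dthree$ for its analogue of Sobolev class $H^{q}$, and $H_{3}^{q}$ for the space of $H^{q}$ vector fields which vanish at these points. Throughout, $q\ge4$ is an integer. We use three known facts.
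\begin{itemize}
  \item The Weil--Petersson metric and its spray are smooth on $\Dthree$, and its geodesics are described by~\eqref{eq:Euler}~\cite[Section 6.2]{EK2014}.
  \item Solutions with data in $H^{q}$ remain in $H^{q}$ for all time~\cite{PW2018}.
  \item The sectional curvature of the metric is non-positive~\cite{TT2006}.
\end{itemize}
By the first two, the exponential map at the identity is a smooth map $\riem:H_{3}^{q}\to\Dthree$.

\begin{thm}\label{thm:WP}
The map $\riem$ is a diffeomorphism from $H_{3}^{q}$ onto $\Dthree$ for each $q\ge4$, and from $\bigcap_{q}H_{3}^{q}$ onto $\DiffSthree$. In particular, any two points of $\DiffS/\PSL(2,\RR)$ are joined by a unique smooth geodesic, which depends smoothly on them.
\end{thm}

Here $\bar{m}=0$ and $Hm=Lu$, where $Lu:=u_{xxx}+u_{x}$. Furthermore, $F\ge0$ by Remark~\ref{rem:WP}. Consider the modified Schwarzian derivative
\begin{equation*}
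  Q(\varphi):=\frac{\varphi_{xxx}}{\varphi_{x}}-\frac32\left(\frac{\varphi_{xx}}{\varphi_{x}}\right)^{2}+\frac12\varphi_{x}^{2}.
\end{equation*}
It defines a smooth map $\Dthree\to H^{q-3}$, with differential
\begin{equation}\label{eq:dQ}
  dQ(\varphi)h=\varphi_{x}^{2}\,\big(L(h\circ\varphi^{-1})\big)\circ\varphi .
\end{equation}
Along a geodesic, we have therefore $\partial_{t}Q(\varphi)=R$, and~\eqref{eq:identity} shows that $Q(\varphi)$ is \emph{concave} in $t$ at each point of the circle. Taylor's formula gives
\begin{equation}\label{eq:endpoint}
  Q(\riem(u_{0}))=\tfrac12+Lu_{0}-\mathcal{K}(u_{0}),
\end{equation}
where
\begin{equation*}
  \mathcal{K}(u_{0}):=\int_{0}^{1}(1-t)\,\varphi_{x}^{2}\,\big(F(u)\circ\varphi\big)\,dt\ge0 .
\end{equation*}
These relations extend from smooth data to $u_{0}\in H_{3}^{q}$ by continuity.

The term $\mathcal{K}$ is of lower order. Indeed, for $n\ge0$,
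\begin{equation*}
  \big|\widehat{F(u)}(n)\big|=2\Big|\sum_{k\ge1}(k+2n)\,a(k)\,\hat{u}(k+n)\,\overline{\hat{u}(k)}\Big|\le C\norm{Lu}_{L^{1}}\sum_{l>n}l\abs{\hat{u}(l)},
\end{equation*}
and Hardy's inequality for sequences yields
\begin{equation}\label{eq:F-estimate}
  \norm{F(u)}_{H^{j-2}}\le C\norm{Lu}_{L^{1}}\norm{u}_{H^{j}},\qquad j\ge2 .
\end{equation}

\begin{lem}\label{lem:a-priori}
If $\psi=\riem(u_{0})$ ranges over a compact subset of $\Dthree$, then $\mathcal{K}(u_{0})$ stays bounded in $H^{q-2}$.
\end{lem}

\begin{proof}
All the bounds below are uniform in $\psi$ and in $t\in[0,1]$. By~\eqref{eq:endpoint}, we have $Lu_{0}\ge Q(\psi)-\frac12$. Since $Lu_{0}$ has mean zero, it is bounded in $L^{1}$. By concavity,
\begin{equation*}
  \tfrac12(1-t)+t\,Q(\psi)\le Q(\varphi(t))\le\tfrac12+t\,Lu_{0},
\end{equation*}
so that $Q(\varphi(t))$ is bounded in $L^{1}$ too.

The plane curve $f=\varphi_{x}^{-1/2}\big(\cos\frac{\varphi}{2},\sin\frac{\varphi}{2}\big)$ solves Hill's equation $f''+\frac12Q(\varphi)f=0$ on $[0,2\pi]$, with Wronskian $1/2$. Let $\tilde{f}$ be the solution with $\tilde{f}(0)=(1,0)$ and $\tilde{f}'(0)=(0,1/2)$. Then $f=T\tilde{f}$ with $T\in\mathrm{SL}(2,\RR)$. By Gronwall's lemma, $\tilde{f}$ and $\tilde{f}'$ are bounded, and the Wronskian shows that $1/|\tilde{f}|$ is bounded. The polar angle of $\tilde{f}$ increases by $\pi$ over a period, at the rate $\frac12|\tilde{f}|^{-2}$. So the three lines spanned by $\tilde{f}$ at the three fixed points are uniformly separated. Since $T$ maps them to three fixed distinct lines, $T$ and $T^{-1}$ are bounded. Hence $\varphi_{x}=\abs{f}^{-2}$ is bounded above and below.

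As $R(t)\le R(0)=Lu_{0}$ and $Lu(t)$ has mean zero, it follows that
\begin{equation*}
  \norm{Lu(t)}_{L^{1}}=2\int_{\Circle}\frac{\max(R,0)}{\varphi_{x}}\,dx\le C .
\end{equation*}
In particular, $u$ is bounded in $H^{2}$. Suppose that $u$ is bounded in $H^{j}$, where $2\le j\le q$. Then the flow and its inverse are bounded in $H^{j}$, and $\mathcal{K}(u_{0})$ is bounded in $H^{j-2}$ by~\eqref{eq:F-estimate}. If $j<q$, then~\eqref{eq:endpoint} shows that $Lu_{0}$, and so $m_{0}$, is bounded in $H^{j-2}$. By~\eqref{eq:momentum}, the same is true of $m(t)$, which means that $u$ is bounded in $H^{j+1}$. The induction ends at $j=q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:WP}]
(a) \emph{The map $\riem$ is a local diffeomorphism.} By~\eqref{eq:endpoint}, $\mathcal{K}$ is a smooth map from $H_{3}^{q}$ to $H^{q-3}$. By~\eqref{eq:F-estimate} and the continuity of the geodesic flow, it sends a neighbourhood of each point into a bounded subset of $H^{q-2}$. Its differential is therefore compact. The operator $L:H_{3}^{q}\to H^{q-3}$ is injective, with closed range of codimension $3$. By~\eqref{eq:dQ}, the same holds for $dQ(\psi)$. From
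\begin{equation*}
  dQ(\psi)\circ d\riem(u_{0})=L-d\mathcal{K}(u_{0}),
\end{equation*}
we deduce that $d\riem(u_{0})$ is Fredholm of index $0$. An element of its kernel defines a Jacobi field $J$ with $J(0)=J(1)=0$. The curvature being non-positive, the squared length of $J$ is convex, so $J=0$. Thus $d\riem(u_{0})$ is invertible.

(b) \emph{It is proper.} Suppose that $\riem(u_{n})$ converges in $\Dthree$. By Lemma~\ref{lem:a-priori}, a subsequence of $\mathcal{K}(u_{n})$ converges in $H^{q-3}$. By~\eqref{eq:endpoint}, so does $Lu_{n}$, and then $u_{n}$ converges in $H_{3}^{q}$.

(c) A proper local diffeomorphism between connected Banach manifolds is a covering. The lifts to $\RR$ of the elements of $\Dthree$ which fix the lifted points form a convex set, so $\Dthree$ is simply connected and $\riem$ is a diffeomorphism. The inverses for different values of $q$ agree, by injectivity for $q=4$. They define a smooth inverse on $\DiffSthree$. The last assertion follows by right-invariance.
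\end{proof}

\appendix

\section{Fourier multipliers}
\label{sec:multipliers}

We prove here Proposition~\ref{prop:admissible}. For a rapidly decreasing sequence $(z_{k})_{k\ge1}$ and $j\ge0$, set
\begin{equation*}
  S_{j}=\sum_{k>j}z_{k},\qquad T_{j}=\sum_{k>j}(k-j)z_{k},
\end{equation*}
so that $S_{j}=T_{j}-T_{j+1}$. Since $z_{k}=S_{k-1}-S_{k}$, we have for $r>0$
\begin{equation}\label{eq:tails}
  \sum_{k\ge1}k^{r}\abs{z_{k}}^{2}\le4\sum_{j\ge0}(j+1)^{r}\abs{S_{j}}^{2}.
\end{equation}

\begin{lem}\label{lem:discrete}
Put $a_{k}=a(k)$ for $k\ge1$ and $a_{0}=a_{-1}=0$. Then
\begin{equation*}
  \mathcal{M}_{a}(z)=\sum_{j\ge0}\big(b_{j}\abs{T_{j}}^{2}+d_{j}\abs{S_{j}}^{2}\big),
\end{equation*}
where $b_{j}=2(a_{j+1}-2a_{j}+a_{j-1})$ and $d_{j}=(j-1)a_{j+1}-(j+2)a_{j}$.
\end{lem}

\begin{proof}
We must check that, for $1\le k\le l$,
\begin{equation*}
  (2l-k)a_{k}=\sum_{0\le j<k}\big(b_{j}(k-j)(l-j)+d_{j}\big).
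\end{equation*}
Both sides are affine in $l$. They have the same slope, since $\sum_{j<k}b_{j}(k-j)=2a_{k}$. So we may take $l=k$, in which case both sides vanish for $k=0$. When $k$ is replaced by $k+1$, the right hand side increases by
\begin{equation*}
  \sum_{j\le k}b_{j}\big((k-j)+(k+1-j)\big)+d_{k}=2a_{k}+2a_{k+1}+d_{k}=(k+1)a_{k+1}-ka_{k},
\end{equation*}
and so does the left hand side.
\end{proof}

\begin{rem}\label{rem:WP}
For $a_{k}=k^{3}-k$, we find $b_{j}=12j$ and $d_{j}=0$. Hence $\mathcal{M}_{a}\ge0$.
\end{rem}

\begin{proof}[Proof of Proposition~\ref{prop:admissible}]
Only the values $a(k)$, $k\ge1$, matter.

(a) Let $a(k)=k^{r}$ with $r=2s>3$. For $0<k\le l$, a direct integration gives
\begin{equation*}
  (2l-k)k^{r}=2r(r-1)\int_{0}^{k}\tau^{r-2}(k-\tau)(l-\tau)\,d\tau+(r-3)\int_{0}^{k}\tau^{r}\,d\tau .
\end{equation*}
Therefore
\begin{align*}
  \mathcal{M}_{a}(z)&=2r(r-1)\int_{0}^{\infty}\tau^{r-2}\Big|\sum_{k>\tau}(k-\tau)z_{k}\Big|^{2}d\tau+(r-3)\int_{0}^{\infty}\tau^{r}\Big|\sum_{k>\tau}z_{k}\Big|^{2}d\tau\\
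  &\ge\frac{r-3}{r+1}\sum_{j\ge0}(j+1)^{r}\abs{S_{j}}^{2},
\end{align*}
and~\eqref{eq:admissible} follows from~\eqref{eq:tails}.

(b) Let $a(k)=(1+k^{2})^{2}$. In Lemma~\ref{lem:discrete}, we have
\begin{equation*}
  b_{0}=8,\quad b_{1}=34,\quad b_{2}=108,\qquad d_{0}=-4,\quad d_{1}=-12,\quad d_{2}=0 .
\end{equation*}
For $j\ge3$, we have $b_{j}>0$ by convexity, and
\begin{equation*}
  d_{j}=j^{4}+2j^{3}-4j^{2}-5j-6\ge c\,(j+1)^{4}.
\end{equation*}
The two negative terms are absorbed by means of
\begin{equation*}
  4\abs{S_{0}}^{2}\le6\abs{T_{0}}^{2}+12\abs{T_{1}}^{2},\qquad12\abs{S_{1}}^{2}\le18\abs{T_{1}}^{2}+36\abs{T_{2}}^{2}.
\end{equation*}
There remains a positive multiple of $\abs{T_{0}}^{2}+\dotsb+\abs{T_{3}}^{2}$, which controls $\abs{S_{j}}^{2}$ for $j\le2$. Hence $\mathcal{M}_{a}(z)\ge c\sum_{j}(j+1)^{4}\abs{S_{j}}^{2}$, and we apply~\eqref{eq:tails}.

(c) Suppose that $a$ satisfies~\eqref{eq:admissible} and that $h$ is positive and non-decreasing on $k\ge1$. With $h(0):=0$, we have
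\begin{equation*}
  \mathcal{M}_{ha}(z)=\sum_{j\ge1}\big(h(j)-h(j-1)\big)\,\mathcal{M}_{a}\big(z\,\mathbf{1}_{k\ge j}\big).
\end{equation*}
So $ha$ satisfies~\eqref{eq:admissible} with the same constant. Together with (b), this covers $(1+k^{2})^{s}$ for $s\ge2$.
\end{proof}

\section{Estimates for conjugate functions}
\label{sec:conjugate}

The first lemma is a version of Kolmogorov's inequality for the multivalued function $\sqrt{g}$. Its proof follows the method of superharmonic majorants, as in~\cite{Pic1972}.

\begin{lem}\label{lem:Kolmogorov}
Let $g$ be holomorphic in the unit disc and continuous on its closure. For $0<\gamma<1/2$, we have
\begin{equation*}
  (1-2\gamma)\int_{\Circle}\abs{g}^{\gamma}\,dx\le\int_{\Circle}\Phi(g)\,dx+2\pi\big(1+\abs{g(0)}^{1/2}\big).
\end{equation*}
\end{lem}

\begin{proof}
Let $h(w)=(1+w)^{2\gamma}-w$ for $\re w\ge0$. On the imaginary axis,
\begin{equation*}
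  \re h'(w)\le2\gamma\abs{1+w}^{2\gamma-1}-1<0 .
\end{equation*}
So the extension of $\re h$ to $\CC$ by reflection across this axis is superharmonic. As $\re h(\bar{w})=\re h(w)$, this extension is even in $w$. Therefore
\begin{equation*}
  U(\zeta):=\re h\big(\sqrt{-i\zeta}\,\big)
\end{equation*}
is continuous on $\CC$ and superharmonic on $\CC\setminus\set{0}$, and hence on $\CC$. Since $\abs{\arg(1+w)}\le\pi/2$, $\abs{1+w}\ge\abs{w}$ and $\cos\pi\gamma\ge1-2\gamma$, we have
\begin{equation*}
  (1-2\gamma)\abs{\zeta}^{\gamma}-\Phi(\zeta)\le U(\zeta)\le1+\abs{\zeta}^{1/2}.
\end{equation*}
The function $U\circ g$ is superharmonic, so that $\int_{\Circle}U(g)\,dx\le2\pi\,U(g(0))$.
\end{proof}

\begin{lem}\label{lem:sign}
Let $m$ be real and smooth, $g=m+iHm$, $\sigma\ge0$ and $0<\gamma<1$. If $I$ is an arc of length $d\le1$ and $m$ has a constant sign on $3I$, then
\begin{equation}\label{eq:local}
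  \int_{I}\abs{g}^{\gamma}dx\le C\,d^{\,1-\gamma(\sigma+1/2)}\norm{m}_{H^{-\sigma}}^{\gamma}.
\end{equation}
If $m$ has at most $2N$ sign changes and $\gamma(\sigma+1/2)<1$, then
\begin{equation}\label{eq:global}
  \int_{\Circle}\abs{g}^{\gamma}dx\le CN\norm{m}_{H^{-\sigma}}^{\gamma}.
\end{equation}
The constants depend only on $\gamma$ and $\sigma$.
\end{lem}

\begin{proof}
Let $\chi\ge0$ be a standard cut-off function at scale $d$, equal to $1$ on $2I$ and supported in $3I$. Since $\chi m$ has a constant sign,
\begin{equation*}
  \norm{\chi m}_{L^{1}}=\abs{\langle m,\chi\rangle}\le Cd^{1/2-\sigma}\norm{m}_{H^{-\sigma}} .
\end{equation*}
The Hilbert transform is of weak type $(1,1)$, so that
\begin{equation*}
  \int_{I}\abs{\chi m+iH(\chi m)}^{\gamma}dx\le Cd^{1-\gamma}\norm{\chi m}_{L^{1}}^{\gamma}.
\end{equation*}
For $x\in I$, the function $y\mapsto(1-\chi(y))\cot\frac{x-y}{2}$ has $H^{\sigma}$ norm at most $Cd^{-1/2-\sigma}$. This is immediate for integer $\sigma$ and follows by interpolation in general. Hence
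\begin{equation*}
  \abs{H\big((1-\chi)m\big)}\le Cd^{-1/2-\sigma}\norm{m}_{H^{-\sigma}}\quad\text{on } I .
\end{equation*}
These three inequalities give~\eqref{eq:local}.

To obtain~\eqref{eq:global}, cover the complement of the $2N$ points by a Whitney family of arcs $I$ of dyadic lengths, such that $3I$ contains none of these points. It can be chosen with at most $CN$ arcs of each length. We then add up the estimates~\eqref{eq:local}.
\end{proof}

\end{document}
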